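\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\DeclareMathOperator{\ITPFI}{ITPFI}
\DeclareMathOperator{\III}{III}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Erg}{Erg}
\DeclareMathOperator{\dist}{dist}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\eps{\varepsilon}

\begin{document}

\title{Additive encodings and Araki-Woods factors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that isomorphism of $\ITPFI_2$ factors is Borel bireducible with isomorphism of all injective factors. In particular it is complete analytic, and so not Borel. This strengthens the theorem of Sasyk and T\"ornquist that $\ITPFI_2$ factors are not classifiable by countable structures. It follows that orbit equivalence of binary odometers with product measures is as complex as orbit equivalence of arbitrary ergodic nonsingular transformations.
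\end{abstract}

\section{Introduction}

This paper concerns the complexity of the isomorphism problem for von Neumann factors, a subject developed in \cite{ST09,ST10}. All factors have separable predual, and all measure spaces are standard.

Complexity is measured by \emph{Borel reducibility}. For equivalence relations $E$ and $F$ on standard Borel spaces, $E\leq_B F$ means that some Borel map $f$ satisfies $xEx'\iff f(x)Ff(x')$. If also $F\leq_B E$, the relations are \emph{bireducible}, and the two classification problems are equally hard.

An \emph{Araki-Woods} or $\ITPFI$ factor is an infinite tensor product of matrix algebras with respect to faithful states. It is $\ITPFI_2$ if all the matrices can be taken $2\times 2$. Woods \cite{Wo} proved that isomorphism of $\ITPFI_2$ factors is not smooth. Sasyk and T\"ornquist \cite{ST10} proved, using turbulence, that it is not classifiable by countable structures.

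Much more is known for the class of all injective factors. In type $\III$ these are classified by the flow of weights \cite{Co,Kr,Ha}, and conjugacy of ergodic transformations is complete analytic by the theorem of Foreman, Rudolph and Weiss \cite{FRW}. This does not apply directly to Araki-Woods factors, whose flows are very special. They are approximately transitive \cite{CW85}. In the $\ITPFI_2$ case they are moreover infinitely divisible, which is a further restriction \cite{GSW,BV}. To our knowledge it has been open whether isomorphism is Borel for either class. We show that these restrictions do not simplify the classification at all.

\begin{theorem}\label{main}
The isomorphism relation for $\ITPFI_2$ factors is Borel bireducible with the isomorphism relation for all injective factors. It is complete analytic, and in particular not Borel.
\end{theorem}

Since $\ITPFI_2$ factors are injective, this is the largest complexity they could have. The same conclusion follows for every intermediate class, including all Araki-Woods factors.

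By Connes and Woods \cite{CW89}, flows of weights of $\ITPFI$ factors are boundaries of time dependent random walks. Berendschot and Vaes \cite{BV} showed that the $\ITPFI_2$ case corresponds to compound Poisson steps with positive jumps. Our task is thus to store an arbitrary ergodic action in such a boundary, in a way that depends only on its conjugacy class. The main tool comes from cryptography: the \emph{additive randomized encodings} of Halevi, Ishai, Kushilevitz and Rabin \cite{HIKR}, shown to exist for all finite functions by Bitansky, Erabelli, Garg and Ishai \cite{BEGI}. In \S 2 we construct the version we need, which allows a variable number of summands. In \S 3 we use it to show that every finitely supported probability measure on an abelian group is, approximately and up to translation, the fibre of a compound Poisson measure. Theorem \ref{main} is proved in \S 4.

\medskip

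Through Krieger's theorem we also get a result in ergodic theory.

\begin{theorem}\label{odometer}
Orbit equivalence of ergodic nonsingular transformations of non-atomic spaces is Borel reducible to orbit equivalence of the odometer on $\{0,1\}^\N$ equipped with non-atomic product measures. The latter relation is complete analytic.
\end{theorem}

\section{An encoding lemma}

Distances between measures are taken in the total variation norm, for which convolution with a probability measure and push-forward are contractions. A \emph{compound Poisson measure} on an abelian group is the law of a finite sum $\sum_s N_s s$, where the $s$ are group elements and the $N_s$ are independent Poisson variables.

Let $F$ be a function on a finite product $\prod_{i\in R}X_i$ of finite sets. We call the elements of $R$ \emph{participants}. An \emph{encoding} of $F$ consists of a finite $\F_3$-vector space $G$ and measures $e_i(x)\in\Prob(G)$ for $i\in R$, $x\in X_i$. These data depend on an integer parameter, which we suppress, while $F$ stays fixed. We write $\mu\approx\mu'$ if $\|\mu-\mu'\|\to0$, and $\mu\perp\mu'$ if $\|\mu-\mu'\|\to2$, as the parameter tends to infinity. We usually describe $e_i(x)$ by saying how participant $i$ draws a sample from it.

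For $H\subseteq R$ and $x\in\prod_{i\in H}X_i$, let $e_H(x)$ be the convolution of the $e_i(x_i)$, $i\in H$. Let $F_x=F(x,\cdot)$ be the \emph{residual function} of the remaining variables. The encoding is
\begin{itemize}
\item \emph{correct} if $e_R(x)\perp e_R(x')$ whenever $F(x)\neq F(x')$;
\item \emph{private at $H$} if $e_H(x)\approx e_H(x')$ whenever $F_x=F_{x'}$.
\end{itemize}
For a correct encoding, contractivity gives $e_H(x)\perp e_H(x')$ whenever $F_x\neq F_{x'}$. As there are finitely many $x$, some map on $G$ then recovers $F_x$ from a sample of $e_H(x)$ with probability tending to $1$.

The first lemma is a case of the theorem of \cite{BEGI}. We include a short proof, based on the leftover hash lemma \cite{ILL}.

\begin{lemma}\label{two}
Every function $F:I\times J\to K$ of two variables has a correct encoding that is private at the full set of participants.
\end{lemma}

\begin{proof}
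On $\F_3$ let $\alpha=(\frac23,\frac16,\frac16)$ and $\beta=(0,\frac12,\frac12)$. Then
$$
\alpha*\alpha=\beta*\beta=P=(\tfrac12,\tfrac14,\tfrac14),\qquad \alpha*\beta=Q=(\tfrac16,\tfrac5{12},\tfrac5{12}).
$$
The entropy of $Q$ is smaller than that of $P$, since $6(12/5)^5<2^9$. For $j\in J$ let $\alpha_j$ be the product measure on $\F_3^J$ with $\alpha$ in place $j$ and $\beta$ elsewhere. Define $\beta_j$ in the same way with $\alpha$ and $\beta$ exchanged. Then $\alpha_j*\beta_j=Q^{\otimes J}$. For $k\neq j$ the measure $\alpha_k*\beta_j$ has two factors $P$ in place of $Q$, hence larger entropy. Fix $h$ strictly between these two entropies.

Let $M$ be the parameter, $r=\lfloor Mh/\log 3\rfloor$, and let $u$ be uniform on $\F_3^r$. For a uniformly random linear map $L:(\F_3^J)^M\to\F_3^r$ and any probability measure $p$ on its domain, Cauchy-Schwarz gives
$$
\mathbb E\|L_*p-u\|^2\leq 3^r\sum_v p(v)^2.
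$$
By the law of large numbers, for $k\neq j$ we have $(\alpha_k*\beta_j)^{\otimes M}\approx p$ for some $p$ whose atoms are $o(3^{-r})$. On the other hand, $(Q^{\otimes J})^{\otimes M}$ is asymptotically carried by $o(3^r)$ points. So we can fix $L$ such that the images $\tilde\alpha_j,\tilde\beta_j$ of $\alpha_j^{\otimes M},\beta_j^{\otimes M}$ satisfy
$$
\tilde\alpha_k*\tilde\beta_j\approx u\quad(k\neq j),\qquad \tilde\alpha_j*\tilde\beta_j=\tau,\qquad\tau\perp u,
$$
with $\tau$ independent of $j$.

Let $G=(\F_3^r)^{K\times J}$. On input $j$, the second participant puts independent samples of $\tilde\beta_j$ in all coordinates. On input $i$, the first participant picks a random permutation $s$ of $J$. It puts a sample of $\tilde\alpha_k$ in coordinate $(F(i,k),s(k))$ for each $k\in J$, and uniform elements elsewhere. Given $s$, the sum has independent coordinates, with law $\tau$ at $(F(i,j),s(j))$ and asymptotically $u$ elsewhere. Since $s(j)$ is uniform, privacy follows. Correctness follows from $\tau\perp u$.
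\end{proof}

Next we allow participants to be absent, provided that a distinguished one, the \emph{dealer}, is present. The table used below is a standard device of non-interactive secure computation \cite{BGIKMP}.

\begin{lemma}\label{dealer}
Let $R\neq\emptyset$, and let $F$ map $X_0\times\prod_{i\in R}X_i$ to a finite abelian group $K$. Then $F$ has a correct encoding that is private at every $H$ containing $0$.
\end{lemma}

\begin{proof}
On input $x_0$ the dealer picks a random enumeration $(v^k)_k$ of $\prod_{i\in R}X_i$. It also picks elements $u_i^k\in K$, uniformly subject to $\sum_{i\in R}u_i^k=F(x_0,v^k)$ for each $k$. For $i\in R$ it forms a function $t_i$ on $X_i$: the value $t_i(x)$ is the list whose $k$-th entry is $u_i^k$ if $v_i^k=x$, and is blank otherwise. In a separate direct summand for each $i$, the dealer and $i$ use Lemma \ref{two} to encode the evaluation $(t_i,x_i)\mapsto t_i(x_i)$.

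Let $0\in H$. Given the dealer's choices, the law of the sum asymptotically depends only on the lists $t_i(x_i)$ for $i\in H\setminus\{0\}$ and the functions $t_i$ for $i\notin H$. For each $k$, these data record which $i\in H\setminus\{0\}$ satisfy $v_i^k=x_i$, the values $v_i^k$ for $i\notin H$, and some of the $u_i^k$. The first two items have a joint law independent of $x$, as we see by permuting the sets $X_i$. Given them, the recorded $u_i^k$ are independent and uniform, with one exception. If $v_i^k=x_i$ for all $i\in H\setminus\{0\}$, then all the $u_i^k$ are recorded, and they are conditioned to have sum $F_x((v_i^k)_{i\notin H})$. This proves privacy.

If everybody is present, the lists can be recovered from the sum. Exactly one $k$ is blank in none of them, and it yields $F(x)$.
\end{proof}

We now replace the dealer by many \emph{servers}, which have no input and of which a few may be absent. The inputs are distributed by replicated secret sharing \cite{ISN}.

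\begin{lemma}\label{servers}
For every function $F$ on $\prod_{i\in R}X_i$ there is $d\geq1$ with the following property. Let $t\geq1$, and let $S$ be a finite set of servers with $|S|>(d+1)t$. Then $F$ has a correct encoding with participants $R\sqcup S$ that is private at every $H$ with $|S\setminus H|\leq t$.
\end{lemma}

\begin{proof}
Choose a finite field $\F$ that contains the values of $F$ and maps onto each $X_i$, and lift the inputs to $\F$. Then $F$ becomes a polynomial, of degree less than $|\F|$ in each variable and of total degree at most some $d\geq 1$. The residual function $F_x$ determines the polynomial obtained by substituting $x$.

Participant $i\in R$ picks $s_{i,T}\in\F$, indexed by the $t$-element subsets $T\subseteq S$, uniformly subject to $\sum_Ts_{i,T}=x_i$. Say that the server $j$ \emph{holds} the variable $s_{i,T}$ if $j\notin T$, and that it holds a monomial if it holds all its variables. Below, $m$ ranges over the monomials of degree at most $d$ in these variables. Each has more than $t$ holders. So we may write
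$$
F\Big(\big(\textstyle\sum_Ts_{i,T}\big)_i\Big)=\sum_{j\in S}P_j^0,
$$
where $P_j^0$ involves only monomials held by $j$. For each $m$ and each pair of distinct holders $j,j'$ of $m$, server $j$ picks a uniform $r_{m,j,j'}\in\F$. Put
$$
P_j=P_j^0+\sum_{m,j'}(r_{m,j,j'}-r_{m,j',j})\,m .
$$
In a separate summand for each $j$, encode the value of $P_j$ by Lemma \ref{dealer}, with $j$ as dealer. Here each participant supplies those of its choices that occur in $P_j$. Since $\sum_jP_j=F$, this encoding is correct.

Fix $H$, and a $t$-element set $T_0\supseteq S\setminus H$. Call \emph{exposed} the $s_{i,T}$ with $i\in H$ and $T\neq T_0$, and the $r_{m,j,j'}$ with $j\in H$ and $j'\notin H$. They are independent and uniform whatever $x$ is, and we condition on them. An absent server holds no $s_{i,T_0}$. So for $j\notin H$ the law of the $j$-th summand depends only on exposed values.

For $j\in H$, given all choices, the law of the $j$-th summand asymptotically depends only on the residual function of $P_j$. This is
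$$
Q_j-\sum_{j'\notin H}\sum_m r_{m,j',j}\,m,
$$
where $Q_j$ is a polynomial in the variables $s_{i,T}$, $i\notin H$, held by $j$. The double sum involves only exposed values and variables of absent participants. It therefore suffices to show that the law of $(Q_j)_{j\in S\cap H}$ depends only on $F_x$.

With the choices of the present participants substituted, we have
$$
\sum_{j\in S\cap H}Q_j=F_x\Big(\big(\textstyle\sum_Ts_{i,T}\big)_{i\notin H}\Big)-\sum_{j\notin H}P_j^0+\sum_{j\in H,\ j'\notin H}\ \sum_m r_{m,j,j'}\,m,
$$
and this is determined by $F_x$ and the exposed values. Now let $m$ be a monomial, possibly $1$, in the variables $s_{i,T}$ with $i\notin H$. The $r_{m,j,j'}$ with $j,j'\in H$ affect only the coefficients of $m$ in the $Q_j$. As $j$ ranges over the present holders of $m$, they make these coefficients uniform subject to their sum, independently for different $m$. So $(Q_j)$ is uniform subject to the displayed identity.
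\end{proof}

A \emph{configuration} over a finite alphabet $\Sigma$ is a finite multiset $\omega\in\N^\Sigma$, and $|\omega|$ is its size. Suppose a bound $n$ has been fixed. The \emph{extensions} of $\omega$ are the configurations $\omega+\kappa$ of size at most $n$. If $z$ maps configurations to an abelian group, its \emph{germ} at $\omega$ is the function
$$
\Delta z(\omega):\kappa\mapsto z(\omega+\kappa)-z(\omega),\qquad|\kappa|\leq n-|\omega|.
$$
Note that the domain of the germ determines $|\omega|$. The main result of this section is the following.

\begin{lemma}\label{encoding}
Let $A$ be a countable abelian group, $z:\N^\Sigma\to A$, $n\geq 1$ and $\eps>0$. There are a finite abelian group $B$, a map $C:B\to A$, measures $\pi_g\in\Prob(B)$ indexed by the germs of $z$, a compound Poisson measure $e_0$ on $A\times B$, and finitely supported $e_s\in\Prob(A\times B)$ for $s\in\Sigma$, with the following property. Whenever $1\leq|\omega|\leq n$, the convolution of $e_0$ and the $e_s^{*\omega(s)}$, $s\in\Sigma$, is within $\eps$ of the law of
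$$
(z(\omega)+C(b),\,b),\qquad b\sim\pi_{\Delta z(\omega)}.
$$
\end{lemma}

\begin{proof}
It suffices to obtain an error $O(\eps)$. Choose a finite $\Phi\subseteq A$ whose uniform measure moves by less than $\eps$ under translation by each $z(\omega)$, $|\omega|\leq n$. Let $R=\{1,\dots,n\}$ and $X_i=(\Sigma\times\Phi)\cup\{\emptyset\}$. Define $F$ to be $\sum a_i-z(\{s_i\})$, where $(s_i,a_i)$ runs over the entries different from $\emptyset$ and $\{s_i\}$ is a multiset. Let $d$ be given by Lemma \ref{servers}. Choose $\lambda'$, $n'$ and $t$ such that $n'>(d+1)t$, and such that a Poisson variable $N'$ of mean $\lambda'$ lies in $[n'-t,n']$ with probability at least $1-\eps$. Take the encoding $(G,e_i)$ of Lemma \ref{servers} with $|S|=n'$.

Identify $G$ with a field of characteristic $3$. Let $U=G^k\times G^k$, with $k$ tending to infinity with the parameter, and let $h(u,v)=u\cdot v$. If $w,w'\in U$ are independent and uniform, then
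\begin{equation}\label{collision}
(w+w',\,h(w)+h(w'))\text{ is asymptotically uniform on }U\times G.
\end{equation}
Indeed, given $w+w'=(u_0,v_0)$ and writing $w=(u,v)$, the second coordinate is $2(u-u_0/2)\cdot(v-v_0/2)$ plus a constant.

Put $B_0=(\Z/(n+n'+1)\times U)^{R\sqcup S}\times G$ and $B=B_0^M$, where $M$ is chosen below. To sample $e_s$, pick a uniform $a\in\Phi$ and use it as the $A$-coordinate. Then do the following independently in each copy of $B_0$. Pick a uniform \emph{role} $i\in R$ and a uniform $w\in U$. Put $(1,w)$ in coordinate $i$, and put $h(w)$ plus a sample of $e_i(s,a)$ in $G$. Define $e'$ in the same way, with $A$-coordinate $0$, roles in $S$ and no input. Let $e_0$ be the law of a sum of $N'$ independent samples of $e'$.

Consider the total sum $(a,b)$ for a configuration $\omega$. Condition on $N'\in[n'-t,n']$, on the $A$-coordinates of the summands, and on the roles, and put $u=a-z(\omega)$. The copies of $B_0$ are then independent. In a copy where some role is repeated, \eqref{collision} shows that the occupied $U$-coordinates and the $G$-coordinate are asymptotically independent and uniform. In a copy with no repetition, let $H$ be the set of occupied roles. There we see uniform $(w_i)_{i\in H}$, together with $\sum h(w_i)$ plus an independent sample of $e_H(x)$, where $x$ lists the inputs. The residual function $F_x$ depends only on $H$, $\Delta z(\omega)$ and $u$, and its value at $(\emptyset,\dots,\emptyset)$ is $u$. The law of the roles depends only on $|\omega|$ and $N'$. So, by privacy, the law of $b$ given $N'$ and $u$ asymptotically depends on $\omega$ only through $\Delta z(\omega)$.

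Choose $M$, independently of the parameter, so that with probability at least $1-\eps$ some copy has no repetition. The first such copy and its set $H$ can be read off from $b$. By correctness there is then a map $C$ such that $C(b)=u$, that is $a=z(\omega)+C(b)$, with probability $1-O(\eps)$. Finally, since $|\omega|\geq1$, the law of $u$ is within $\eps$ of the law of $a$, which depends only on $|\omega|$. So for a large value of the parameter, configurations with the same germ $g$ give laws of $b$ within $O(\eps)$ of each other. Let $\pi_g$ be one of these laws.
\end{proof}

\section{A Poisson approximation lemma}

The aim of this section is the following result. It is essential that $B$, $\pi$ and $C$ do not depend on $\mu$.

\begin{prop}\label{poisson}
Let $A$ be a countable abelian group, $A_0\subseteq A$ finite and $\eps>0$. There are a finite abelian group $B$, a fully supported $\pi\in\Prob(B)$ and a map $C:B\to A$ such that for every $\mu\in\Prob(A_0)$ the law of
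$$
(a+C(b),\,b),\qquad(a,b)\sim\mu\otimes\pi,
$$
is within $\eps$ of a compound Poisson measure on $A\times B$.
\end{prop}

In view of Lemma \ref{encoding}, we need a function of a Poisson configuration whose value has law close to $\mu$ and is almost independent of its germ. Fix $c>0$. For large $\lambda$ we take germs with respect to $n=\lfloor\lambda+c\sqrt\lambda\rfloor$, and call $N$ \emph{admissible} if $\lambda-c\sqrt\lambda\leq N\leq n$. A configuration of admissible size can be extended by at most $2c\sqrt\lambda$ letters. Let $\beta_p$ be the measure on $\{0,1\}$ with $\beta_p(1)=p$.

\begin{lemma}\label{mask}
Let $0<p<\frac12$, $J\geq0$ and $\delta>0$. Let $V$ be an abelian group and $V_0\subseteq V$ a finite set containing $0$. For all large $\lambda$ there are a finite probability space $\Sigma$, functions $D:\N^\Sigma\to V$ and $x:\N^\Sigma\to\{0,1\}^J$, and probability measures $\pi_N$ on germs, such that the following holds. If $N$ is admissible and $\omega$ consists of $N$ independent letters, then
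\begin{enumerate}
\item $D(\omega)=0$ with probability at least $1-\delta$;
\item for every $\varphi:\{0,1\}^J\to V_0$, the law of $\big(\Delta(D+\varphi\circ x)(\omega),\,x(\omega)\big)$ is within $2Jp^2+\delta$ of $\pi_N\otimes\beta_p^{\otimes J}$.
\end{enumerate}
\end{lemma}

Each bit of $x$ will record whether one of many ``boxes'' is empty. The germ of $\varphi\circ x$ detects an empty box, since one more letter fills it. The function $D$ supplies many decoys, which look the same in the germ but contribute nothing to the value.

\begin{proof}
We use induction on $J$, for all $V$, $V_0$ and $\delta$ at once. For $J=0$ take $D=0$. Let $J\geq1$, and put $\delta'=\delta/10$ and $V_1=V_0-V_0$.

\smallskip
\emph{The outer alphabet.} There are $T$ \emph{blocks}. Each has $K$ \emph{boxes}, and one \emph{gate} for each $v\in V_1$. An outer letter consists of independent bits: one for each box, equal to $1$ with probability $L/\lambda$, and a fair bit for each gate. The \emph{count} of a box or gate in a configuration is the number of letters in which its bit is $1$. For $N$ independent letters the counts are independent binomial variables, and they can only increase under extension.

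A gate is \emph{on} if its count is at least $\lambda/2+\theta\sqrt\lambda$, and \emph{dead} if its count is less than $\lambda/2+(\theta-2c)\sqrt\lambda$. A gate that is on stays on in all extensions. A dead gate is not on in any extension. Fix $\theta$ so large that, for large $\lambda$ and all admissible $N$, the gates of a given block are all dead with probability at least $1-\delta'$. By the central limit theorem there is $\delta_0>0$ such that, for large $\lambda$ and all admissible $N$, the event that a given gate is on and the other gates of its block are dead has probability at least $\delta_0$.

For a large number $\rho$ put
$$
T=\lceil e^\rho/\sqrt\rho\,\rceil,\qquad L=\rho T/p,\qquad K=\lceil\rho e^L/L\rceil.
$$
Below, $o(1)$ refers to letting first $\lambda\to\infty$ and then $\rho\to\infty$, uniformly in admissible $N$. As $\lambda\to\infty$, the box counts become Poisson of mean $L$. We have $TKe^{-L}=p+o(1)$, so the law of the number $Y$ of \emph{empty} boxes (those of count $0$) is within $2p^2+o(1)$ of $\beta_p$. Call a block \emph{full} if all its boxes have count at least $2$, and \emph{nearly full} if one box has count $1$ and the others have count at least $2$. Since $KLe^{-L}$ and $K(L+1)e^{-L}$ both equal $\rho+o(1)$, these events have probabilities $(1+o(1))e^{-\rho}$ and $(1+o(1))\rho e^{-\rho}$. Thus
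\begin{equation}\label{ratio}
T\cdot\mathbb P(\text{full})=o(1),\qquad T\cdot\mathbb P(\text{nearly full})=(1+o(1))\sqrt\rho.
\end{equation}
We fix $\rho$ large enough for the estimates that follow.

\smallskip
\emph{The functions.} Apply the induction hypothesis to $V_1^{T+1}\subseteq V^{T+1}$ and $\delta'$. This gives an inner alphabet, functions $D'=(D_0,\dots,D_T)$ and $x'$, and measures $\pi_N'$. Let $\Sigma$ be the product of the outer and inner alphabets. The outer and inner parts of $\omega$ are then independent. For a block $t$, let $E_t$, $B_t$ and $G_{t,v}$ be the indicators that it has an empty box, that it is full, and that its gate $v$ is on. Define $x=(x',x_J)$ with $x_J=\max_tE_t$, and
$$
D=D_0+\sum_{t=1}^T\Big(E_tD_t+\sum_{v\in V_1}G_{t,v}\big(B_tv+(1-B_t)D_t\big)\Big).
$$
Then $D(\omega)=0$ if $D'(\omega)=0$ and no block is full. So (1) follows from \eqref{ratio}.

\smallskip
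\emph{The germ.} Write $\varphi(x',x_J)=\varphi_0(x')+x_J\varphi_1(x')$, where $\varphi_0,\varphi_1$ take values in $V_1$. At a cost of $2p^2+o(1)$ we may assume that $Y$ has law $\beta_p$, keeping the conditional laws given $Y$. When $Y=1$, let $t^*$ be the block with the empty box. At a further cost of $2\delta'$ we may condition its gates to be dead.

Fix the outer part of $\omega$. Define $\Phi:\{0,1\}^{J-1}\to V_1^{T+1}$ by $\Phi_0=\varphi_0$, $\Phi_{t^*}=\varphi_1$ if $Y=1$, and $\Phi_t=0$ otherwise. Put $Z=D'+\Phi\circ x'$. On all extensions of $\omega$ we have
\begin{equation}\label{local}
D+\varphi\circ x=Z_0+\sum_{t\neq t^*}\sum_vG_{t,v}\big(B_tv+(1-B_t)Z_t\big)+E_{t^*}Z_{t^*},
\end{equation}
where the last term is omitted if $Y=0$. Suppose that $D'(\omega)=0$, which costs another $2\delta'$. Then $Z_t(\omega)=0$ for $t\neq0,t^*$, and $Z_{t^*}(\omega)=\varphi_1(x'(\omega))$.

We assign a \emph{type} $\tau_t$ to each block. Suppose that block $t$ is nearly full, that $r$ is its box of count $1$, that its gate $v$ is on, and that its other gates are dead. Then $\tau_t=(r,v)$. The contribution of such a block to the germ of \eqref{local} is
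\begin{equation}\label{spike}
\kappa\mapsto\begin{cases}v&\text{if some letter of $\kappa$ has bit $1$ at $r$},\\ \Delta Z_t(\omega)(\kappa)&\text{otherwise.}\end{cases}
\end{equation}
The contribution of $t^*$ is also given by \eqref{spike}, with $r$ the empty box and $v=-\varphi_1(x'(\omega))$. We give $t^*$ the type $(r,v)$ for these $r$ and $v$. The type of any other block is the list of all its counts. It follows that
$$
\Delta(D+\varphi\circ x)(\omega)=\Psi(\Delta Z(\omega),\tau),\qquad\tau=(\tau_1,\dots,\tau_T),
$$
for a map $\Psi$ that does not depend on $\varphi$.

\smallskip
\emph{The law of the germ.} Given the outer part, the law of $(\Delta Z(\omega),x'(\omega))$ is within $2(J-1)p^2+\delta'$ of $\pi_N'\otimes\beta_p^{\otimes(J-1)}$. At this cost we may treat $\Delta Z(\omega)$, $x'(\omega)$ and the outer part as independent, with these laws. Let $P$ be the law of the type of a block conditioned to have no empty box. Given $x'(\omega)$ and $Y=0$, the law of $\tau$ is $P^{\otimes T}$. Given $x'(\omega)$ and $Y=1$, it is obtained from $P^{\otimes T}$ by replacing a uniformly chosen coordinate by $(r,v)$, with $r$ uniform and $v=-\varphi_1(x'(\omega))$.

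Let $q$ be the $P$-measure of the set of types $(r,v)$ with this $v$. By symmetry $P$ is uniform on that set. So the second law has density $W/(Tq)$ with respect to the first, where $W$ is the number of coordinates in the set. As $W$ is binomial with parameters $T$ and $q$, the two laws are within $(Tq)^{-1/2}$ of each other. By \eqref{ratio} we have $Tq\geq(1+o(1))\delta_0\sqrt\rho$, so this distance is $o(1)$. Hence (2) holds with $\pi_N=\Psi_*(\pi_N'\otimes P^{\otimes T})$, the total error being $2Jp^2+5\delta'+o(1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{poisson}]
We may assume $0\in A_0$, and again an error $O(\eps)$ suffices. Take $c=\eps^{-1/2}$, so that a Poisson variable of mean $\lambda$ is admissible with probability at least $1-\eps$. Take $p=J^{-2/3}$ with $J$ large. Then $2Jp^2<\eps$. Moreover the atoms of $\beta_p^{\otimes J}$ are at most $e^{-J^{1/3}}$, so every $\mu\in\Prob(A_0)$ is within $\eps$ of $\varphi_*\beta_p^{\otimes J}$ for some $\varphi:\{0,1\}^J\to A_0$. Apply Lemma \ref{mask} to $A_0\subseteq A$ with $\delta=\eps$, and with $\lambda$ so large that every admissible $N$ exceeds $n/2$.

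Enlarge the alphabet to the set of all pairs $(s,\varphi)$, and call $\varphi$ the label of $(s,\varphi)$. If more than half of the letters of $\omega$ have the same label $\varphi$, let $z(\omega)$ be the value of $D+\varphi\circ x$ on the first components. Otherwise let $z(\omega)=0$. If $\omega$ has admissible size and all its labels equal $\varphi$, then $\varphi$ has a majority in every extension. So the germ of $z$ at $\omega$ is that of $D+\varphi\circ x$.

Apply Lemma \ref{encoding} to $z$. Given $\mu$, choose $\varphi$ as above. Let $\omega$ consist of a Poisson number, of mean $\lambda$, of independent letters $(s,\varphi)$. By Lemma \ref{mask}, the law of $(\Delta z(\omega),z(\omega))$ is within $O(\eps)$ of $\bar\pi\otimes\mu$, where $\bar\pi$ is a mixture of the $\pi_N$ that does not depend on $\mu$. The average over $\omega$ of the convolutions in Lemma \ref{encoding} is a compound Poisson measure. It is within $O(\eps)$ of the required law, with $\pi=\int\pi_g\,d\bar\pi(g)$. A small perturbation gives $\pi$ full support.
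\end{proof}

\section{Proof of the main theorem}

For $l\geq1$ let $\phi_l$ be the state on $M_2(\C)$ with eigenvalues proportional to $1$ and $2^{-l}$. For a sequence $a=(a(l))_{l\geq1}$ of non-negative integers with infinite support, put
$$
M_a=\bigotimes_{l=1}^\infty(M_2(\C),\phi_l)^{\otimes a(l)}.
$$
Fix a countable abelian group $\Lambda$, and let it act by the shift on $W=[-1,1]^{\N\times\Lambda}$. Let $\Erg(\Lambda)$ be the standard Borel space of ergodic quasi-invariant probability measures on $W$. Every ergodic nonsingular action of $\Lambda$ is conjugate to $(W,\nu)$ for some $\nu\in\Erg(\Lambda)$. We will associate with each $\nu$ a factor $M_{a(\nu)}$ that remembers exactly the conjugacy class of $(W,\nu)$.

The construction goes as follows. We form three successive skew products
$$
X_1=Y_1\times W,\qquad X_2=Y_2\times X_1,\qquad X_3=Y_3\times X_2,
$$
acted on by larger and larger abelian groups. The bases and cocycles do not depend on $\nu$. The first step makes the action the boundary of a random walk, and the second makes the steps of the walk compound Poisson. The third makes a single transformation generate a dense subgroup. The suspension of this transformation will be the flow of weights of $M_{a(\nu)}$. At the end we check that everything is Borel.

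\bigskip

Let $\Gamma$ be a countable abelian group. A \emph{$\Gamma$-space} is a measure space $X$ with a nonsingular action of $\Gamma$. Let $L(X)$ be the Banach lattice of absolutely continuous finite signed measures on $X$, and call its probability measures \emph{states}. For $\xi\in\ell^1(\Gamma)$ and $f\in L(X)$ write $\xi*f=\sum_\gamma\xi(\gamma)\gamma f$. Given $\mu_n\in\Prob(\Gamma)$, $n\geq1$, put $\mu_{n,m}=\mu_{n+1}*\dots*\mu_m$. We say that $X$ is the \emph{boundary} of $(\mu_n)$ if there are states $f_n$, $n\geq0$, such that
\begin{enumerate}
\item[(B1)] $f_{n-1}=\mu_n*f_n$;
\item[(B2)] the increasing sets $\Prob(\Gamma)*f_n$ have dense union in the set of states;
\item[(B3)] $\|\xi*f_n\|=\lim_m\|\xi*\mu_{n,m}\|$ for all $n$ and all $\xi\in\ell^1(\Gamma)$.
\end{enumerate}
These conditions identify $L(X)$, with its order and its $\Gamma$-action, with the inductive limit of copies of $\ell^1(\Gamma)$ under convolution by the $\mu_n$. The dual of this limit is the space of bounded harmonic sequences. So $X$ is determined up to conjugacy, and is the tail boundary of the random walk in the sense of \cite{CW89}. In (B3) the inequality $\leq$ follows from (B1).

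\begin{lemma}\label{criterion}
{\rm(1)} The boundary does not change if we translate the $\mu_n$, insert terms $\delta_0$, or replace $(\mu_n)$ by $(\mu_n')$ with $\sum\|\mu_n-\mu_n'\|<\infty$.

{\rm(2)} Let $\mathcal G$ be a non-empty set of states on $X$ and let $\mathcal M\subseteq\Prob(\Gamma)$. Suppose that for all $g\in\mathcal G$, all $\eps>0$, and all finite families of states $f^i$ and of $\xi^i\in\ell^1(\Gamma)$, there are $g'\in\mathcal G$ and $\mu\in\mathcal M$ with
\begin{equation}\label{step}
\|g-\mu*g'\|<\eps,\quad\dist(f^i,\Prob(\Gamma)*g')<\eps,\quad\|\xi^i*\mu\|<\|\xi^i*g\|+\eps.
\end{equation}
Then $X$ is the boundary of a sequence in $\mathcal M$.
\end{lemma}

\begin{proof}
Suppose that states $g_n$ satisfy $\sum\|g_{n-1}-\mu_n*g_n\|<\infty$, that $\dist(f,\Prob(\Gamma)*g_n)\to0$ for every state $f$, and that
\begin{equation}\label{iso}
\|\xi*\mu_{n,m}\|-\|\xi*\mu_{n,m}*g_m\|\to0\qquad(m\to\infty)
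\end{equation}
for all $n$ and a dense set of $\xi$. Then $f_n=\lim_m\mu_{n,m}*g_m$ exists, $\|f_n-g_n\|\to0$, and (B1)--(B3) hold.

(1) The first two claims are immediate. For the third, apply the observation to $(\mu_n')$ with $g_n=f_n$. For $n<k<m$, the element $\xi*\mu_{n,m}'$ is within $\|\xi\|\sum_{j>k}\|\mu_j-\mu_j'\|$ of $(\xi*\mu_{n,k}')*\mu_{k,m}$. So \eqref{iso} follows from (B3).

(2) Fix dense sequences of states and of elements of $\ell^1(\Gamma)$, and any $g_0\in\mathcal G$. Choose $(g_m,\mu_m)$ by \eqref{step}, with $g=g_{m-1}$ and $\eps=2^{-m}$. As the $f^i$ take the first $m$ states. As the $\xi^i$ take all $\xi*\mu_{n,m-1}$ with $n<m$ and $\xi$ among the first $m$ elements. For such $\xi$ and $n$, the difference in \eqref{iso} is at most $2^{-m}(1+\|\xi\|)$.
\end{proof}

A $\Gamma$-space is \emph{approximately transitive} \cite{CW85} if for all states $g_1,\dots,g_r$ and $\eps>0$ there is a state $f$ with $\dist(g_i,\Prob(\Gamma)*f)<\eps$ for all $i$. The next lemma is due to Connes and Woods \cite{CW89} and to Elliott and Giordano \cite{EG}. We give a proof because we need to make the choices in a Borel way.

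\begin{lemma}\label{AT}
If $X$ is approximately transitive, then the hypothesis of Lemma \ref{criterion}(2) holds for any dense set $\mathcal G$ of states, with $\mathcal M$ the set of finitely supported rational probability measures.
\end{lemma}

\begin{proof}
The conditions \eqref{step} are open, so we may look for arbitrary $g'$ and $\mu$. For a F{\o}lner set $F\subseteq\Gamma$ consider the measure $\hat g=|F|^{-1}\sum_{\gamma\in F}\delta_\gamma\otimes(-\gamma)g$ on $\Gamma\times X$. The action map $\Gamma\times X\to X$ sends it to $g$. Letting $\Gamma$ act on the first coordinate, we have
$$
\|\xi*\hat g\|=|F|^{-1}\sum_{\gamma\in\Gamma}\Big\|\sum_{\beta\in\gamma-F}\xi(\beta)\beta g\Big\|,
$$
which tends to $\|\xi*g\|$ along a F{\o}lner sequence. Take $F$ far along the sequence. Approximate $\hat g$ by a finite convex combination $\sum_jp_j\rho_j\otimes g_j$, with $\rho_j\in\Prob(F)$ and mutually singular states $g_j$. Then $\sum p_j\rho_j*g_j$ is close to $g$, and $\sum p_j\|\xi^i*\rho_j\|$ is close to $\|\xi^i*g\|$. Choose $g'$ such that all $f^i$ are close to $\Prob(\Gamma)*g'$ and each $g_j$ is close to some $\sigma_j*g'$ with $\sigma_j\in\Prob(\Gamma)$. Then $\mu=\sum p_j\rho_j*\sigma_j$ works.
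\end{proof}

Let $X$ be a $\Gamma$-space. Suppose we are given finite abelian groups $B_n$, fully supported measures $\pi_n\in\Prob(B_n)$, and maps $C_n:B_n\to\Gamma$. Put $Y=\prod_n(B_n,\pi_n)$. The \emph{twisted product} is $Y\times X$ with the following action of $\Gamma\times\bigoplus B_n$. The group $\Gamma$ acts on the second coordinate. If $b\in\bigoplus B_n$ and $y'=y+b$, then
\begin{equation}\label{twist}
b\cdot(y,x)=\Big(y',\ \big(\textstyle\sum_n(C_n(y_n)-C_n(y_n'))\big)x\Big).
\end{equation}
We also use an \emph{odometer version}. Here $B_n=\{0,\dots,q_n-1\}$ with $q_n\geq2$, and $\pi_n(q_n-1)\to0$. The acting group is $\Gamma\times\Z$, and the generator $T$ of $\Z$ acts by \eqref{twist}, with $y'$ the image of $y$ under the odometer. In this version we identify a digit $b\in B_n$ with $bh_n\in\Z$, where $h_n=q_1\cdots q_{n-1}$.

\begin{lemma}\label{twisted}
If $X$ is the boundary of $(\mu_n)$, then in either version $Y\times X$ is the boundary of $(\tilde\mu_n)$, where $\tilde\mu_n$ is the law of $(a+C_n(b),b)$ for $(a,b)\sim\mu_n\otimes\pi_n$.
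\end{lemma}

\begin{proof}
Adding a constant to $C_n$ translates $\tilde\mu_n$ and does not change the action. So assume $C_n(0)=0$. Put $\tilde f_n=\delta_0^{\otimes n}\otimes\pi_{>n}\otimes f_n$, where $\pi_{>n}=\bigotimes_{k>n}\pi_k$. The element $(C_n(b),b)$ changes $y_n$ from $0$ to $b$ and leaves $x$ fixed, which gives (B1). All the states $\delta_b\otimes\pi_{>n}\otimes\gamma f_n$ with $b\in B_1\times\dots\times B_n$ and $\gamma\in\Gamma$ are translates of $\tilde f_n$, which gives (B2).

For (B3), let $\xi$ be finitely supported, and consider the first version. For large $m$ we can write $\xi'=\xi*\tilde\mu_{n,m}=\sum_b\xi_b\otimes\delta_b$, with $\xi_b\in\ell^1(\Gamma)$ and $b\in B_1\times\dots\times B_m$. The translates of $\tilde f_m$ by different $b$ lie over disjoint cylinders. Hence
$$
\|\xi*\tilde f_n\|=\sum_b\|\xi_b*f_m\|=\lim_k\|\xi'*\mu_{m,k}\|\geq\lim_k\|\xi'*\tilde\mu_{m,k}\|,
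$$
since $\mu_{m,k}$ is a convolution factor of $\tilde\mu_{m,k}$. In the odometer version, translate $\xi$ so that its $\Z$-coordinates lie in $[0,h_m]$ for all large $m$. Then $\xi'$ has $\Z$-coordinates in $[0,h_{m+1})$, apart from a part of norm at most $\|\xi\|\pi_m(q_m-1)$. So the same computation applies, with an error tending to $0$ as $m\to\infty$.
\end{proof}

We now carry out the three steps.

\begin{lemma}\label{first}
There are $B_n$, $\pi_n$ and $C_n:B_n\to\Lambda$ such that for every $\nu\in\Erg(\Lambda)$ the twisted product $X_1=Y_1\times(W,\nu)$ is approximately transitive for $\Gamma_1=\Lambda\times\bigoplus B_n$.
\end{lemma}

\begin{proof}
Let $(F_n)$ be a F{\o}lner sequence in $\Lambda$, and let $\rho_n$ be uniform on $F_n$. Apply Lemma \ref{two} to the function $(i,t)\mapsto t(i)$, where $1\leq i\leq n$ and $t\in(F_n)^n$. We obtain a finite group $B_n$, measures $e_1(i)$ and $e_2(t)$, and measures $\sigma_k$, $k\in F_n$, with disjoint supports, such that
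$$
\|e_1(i)*e_2(t)-\sigma_{t(i)}\|<1/n.
$$
Let $C_n$ equal $k$ on the support of $\sigma_k$. Let $\pi_n$ be fully supported and within $1/n$ of $\sum_k\rho_n(k)\sigma_k$.

By taking translates and convex combinations, it suffices to approximate states of the form $g_i=\delta_0^{\otimes m}\otimes\pi_{>m}\otimes\nu_i$, $i\leq r$, where the $\nu_i$ are states on $W$. By ergodicity and the Hahn-Banach theorem, the elements $f-\gamma f$ span a dense subspace of $\{f\in L(W):f(W)=0\}$. Hence $\|\rho_n*\nu_i-\rho_n*\nu_1\|\to0$.

Take $n>m,r$ large. The coordinates $y_k$ with $k\neq n$ will keep their product law throughout, and we omit them. In the coordinates $(y_n,w')$, where $w'=C_n(y_n)w$, the group $B_n$ translates $y_n$ and fixes $w'$. In these coordinates $g_i$ is within $1/n$ of $\sum_k\rho_n(k)\sigma_k\otimes k\nu_i$. Let $p_i(\cdot\,|w')$ be the conditional law of $k$ given $w'$ under $\sum_k\rho_n(k)\delta_k\otimes k\nu_i$.

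Draw $w'$ from $\rho_n*\nu_1$. Then draw $t$ such that $t(i)$ has law $p_i(\cdot\,|w')$ for each $i\leq r$. Finally draw $y_n$ from $e_2(t)$. The law $f$ of $(y_n,w')$ is a state, and
$$
\|e_1(i)*f-g_i\|\leq2/n+\|\rho_n*\nu_i-\rho_n*\nu_1\|\qquad(i\leq r).\qedhere
$$
\end{proof}

\begin{lemma}\label{second}
There are data, independent of $\nu$, for a twisted product $X_2=Y_2\times X_1$ with acting group $\Gamma_2$ and an odometer twisted product $X_3=Y_3\times X_2$ with acting group $\Gamma_3=\Gamma_2\times\Z$, such that for every $\nu\in\Erg(\Lambda)$:
\begin{enumerate}
\item $X_3$ is the boundary of a sequence of compound Poisson measures;
\item for each $\gamma\in\Gamma_3$ there are integers $k_j\to+\infty$, independent of $\nu$, with $\|T^{k_j}f-\gamma f\|\to0$ for all $f\in L(X_3)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A_n\ni0$ be finite sets increasing to $\Gamma_1$. Define $Y_2$ by applying Proposition \ref{poisson} to $A_n\subseteq\Gamma_1$ with $\eps=2^{-n}$. By Lemmas \ref{first}, \ref{AT} and \ref{criterion}, $X_1$ is the boundary of finitely supported measures $\mu_n$. After inserting terms $\delta_0$ we may assume that $\mu_n$ is supported in $A_n$. By Lemmas \ref{twisted} and \ref{criterion}(1), $X_2$ is then the boundary of compound Poisson measures $\eta_n$.

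Let $(\gamma_n)$ list each element of $\Gamma_2$ infinitely often. Choose $q_n\geq 2$ such that a Poisson variable of mean $n$ is at least $q_n-1$ with probability less than $2^{-n}$. Define $Y_3$ by letting $\pi_n$ be this Poisson law conditioned on $\{0,\dots,q_n-1\}$, and $C_n(b)=-b\gamma_n$. The $n$-th step given by Lemma \ref{twisted} is within $2^{1-n}$ of the convolution of $\eta_n$ with a Poisson law on the multiples of $(-\gamma_n,h_n)$. This proves (1).

Unless $y_n=q_n-1$, the map $T^{h_n}$ adds $1$ to $y_n$ and acts on $X_2$ by $\gamma_n$. The Poisson law of mean $n$ becomes invariant under adding $1$ as $n\to\infty$. Hence $\|T^{h_n}f-\gamma_nf\|\to0$ for $f=\delta_b\otimes\pi_{>m}\otimes f'$ with $f'\in L(X_2)$, and by density for all $f$. Passing to subsequences and adding constants to the exponents gives (2).
\end{proof}

Let $\zeta_l=(\delta_0+2^{-l}\delta_l)/(1+2^{-l})\in\Prob(\Z)$. The passage from Poisson laws to the $\zeta_l$ at the end of the next proof is as in \cite[\S 3]{BV}.

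\begin{lemma}\label{third}
The $\Z$-space $(X_3,T)$ is the boundary of a sequence of finite convolutions of the measures $\zeta_l$, $l\geq1$. Each $\zeta_l$ occurs only finitely often.
\end{lemma}

\begin{proof}
Let $(\mu_n)$ and $(f_n)$ witness Lemma \ref{second}(1). We verify \eqref{step} for the group $\Z$, with $\mathcal G=\{f_n:n\geq0\}$ and errors $O(\eps)$. Let $g=f_n$, and let states $f^i$ and $\xi^i\in\ell^1(\Z)$ be given. Choose $m$ so large that each $f^i$ is at distance less than $\eps$ from $\Prob(\Gamma_3)*f_m$, and $\|\xi^i*\mu_{n,m}\|<\|\xi^i*f_n\|+\eps$. By Lemma \ref{second}(2), each $f^i$ is also at distance less than $\eps$ from $\Prob(\Z)*f_m$. We take $g'=f_m$.

The measure $\mu_{n,m}$ is compound Poisson, with jumps in a finite set $S\subseteq\Gamma_3$. Let $q:\Z\times\Z^S\to\Gamma_3$ be the homomorphism that sends the generator of $\Z$ to $T$ and the basis vector $s$ to $s$. Then $\mu_{n,m}=q_*\hat\mu$, where $\hat\mu$ is a product of Poisson laws on $\Z^S$. Let $v_1,\dots,v_r$ be a basis of $\ker q$. Let $\kappa$ be the law of $\sum_j\pm N_jv_j$, where the $N_j$ are independent Poisson variables of mean $t$ and the signs are to be chosen. As $t\to\infty$, $\kappa$ becomes invariant under $\ker q$, so $\|\xi*\kappa\|\to\|q_*\xi\|$ for every $\xi\in\ell^1(\Z\times\Z^S)$. Fix $t$ such that, for all choices of signs,
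$$
\|\xi^i*\hat\mu*\kappa\|<\|\xi^i*f_n\|+\eps.
$$

For $s\in S$ choose a large integer $l_s$ with $\|T^{l_s}f_m-sf_m\|$ small. Let $\psi:\Z\times\Z^S\to\Z$ be the homomorphism that is the identity on $\Z$ and sends $s$ to $l_s$. Since $\Gamma_3$ is abelian and acts isometrically,
$$
\|T^{\psi(v)}f_m-q(v)f_m\|\leq\sum_s|v(s)|\,\|T^{l_s}f_m-sf_m\|.
$$
So with suitable $l_s$, the measure $\mu=\psi_*(\hat\mu*\kappa)$ satisfies $\|\mu*f_m-f_n\|<\eps$. Also $\|\xi^i*\mu\|\leq\|\xi^i*\hat\mu*\kappa\|$. Thus \eqref{step} holds for $\mu$.

No $v_j$ lies in $\Z\times\{0\}$. So by choosing the $l_s$ one after another, rapidly increasing, we can make all $|\psi(v_j)|$ as large as we like. Choose the signs so that $\psi(\pm v_j)>0$. Then $\mu$ is a convolution of finitely many Poisson laws, with means fixed in advance, on the multiples of arbitrarily large positive integers $l$. The Poisson law of mean $\tau$ on the multiples of $l$ differs from the $\lfloor\tau2^l\rfloor$-th convolution power of $\zeta_l$ by an amount tending to $0$ as $l\to\infty$. So $\mu$ can be replaced by a convolution of measures $\zeta_l$, and Lemma \ref{criterion}(2) applies.

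If some $\zeta_l$ occurred infinitely often, (B3) with $\xi=\delta_l-\delta_0$ and (B2) would show that $T^l$ is the identity. This is impossible, since the odometer is a factor of $T$.
\end{proof}

Let $a(\nu)(l)$ be the number of occurrences of $\zeta_l$ in Lemma \ref{third}.

\begin{theorem}\label{reduction}
For every countable abelian group $\Lambda$, the map $\nu\mapsto a(\nu)$ on $\Erg(\Lambda)$ can be chosen Borel. Each $M_{a(\nu)}$ is of type $\III_0$, and $M_{a(\nu)}\simeq M_{a(\nu')}$ if and only if $(W,\nu)$ and $(W,\nu')$ are conjugate.
\end{theorem}

\begin{proof}
By \cite[Theorem 3.1]{CW89}, the flow of weights of an $\ITPFI$ factor with eigenvalue lists $(p_{n,i})_i$ is the tail boundary of the random walk on $\R$ with steps $\sum_ip_{n,i}\delta_{-\log p_{n,i}}$. Tail boundaries are unaffected by translating, reordering or grouping the steps; see \cite[\S 3.1]{BV}. For $M_{a(\nu)}$ the steps are translates of the $\zeta_l$, dilated by $\log2$. So the flow of weights is the suspension of $(X_3,T)$ with constant roof $\log2$. It is properly ergodic, since $T$ has the non-atomic odometer $Y_3$ as a factor. Thus $M_{a(\nu)}$ is of type $\III_0$.

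By Krieger's theorem \cite{Kr}, two such factors are isomorphic exactly when their flows are conjugate. This happens exactly when the transformations $T$ are conjugate, since the ergodic components of the time $\log2$ map are copies of $T$.

The bases and cocycles do not depend on $\nu$. So a conjugacy between $(W,\nu)$ and $(W,\nu')$ induces one between the transformations $T$. Conversely, by Lemma \ref{second}(2), a conjugacy between the transformations $T$ intertwines the actions of $\Gamma_3$, and in particular those of $\Lambda$. The group $\Lambda$ acts only on the last coordinate of $X_3=Y_3\times Y_2\times Y_1\times W$, so its ergodic components are copies of $(W,\nu)$. By uniqueness of the ergodic decomposition, $(W,\nu)$ and $(W,\nu')$ are conjugate.

It remains to make Borel choices. Each $X_i$ is a fixed compact metrizable space with a fixed Borel action, and its measure depends on $\nu$ in a Borel way. A fixed countable family of positive continuous densities gives a dense sequence of states for every $\nu$. Convolutions, norms and norm limits of measures are Borel operations. So the conditions \eqref{step} are Borel in $\nu$. In Lemmas \ref{AT} and \ref{third} the pairs $(g',\mu)$ range over countable lists, and at each stage of the recursion we take the first pair that works. The states $f_n$ are then Borel in $\nu$, being norm limits. In Lemma \ref{second} we fix in advance one compound Poisson measure for each $n$ and each rational $\mu\in\Prob(A_n)$. With these choices $a(\nu)$ is Borel in $\nu$.
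\end{proof}

Finally we need the flow of weights in Borel form. We use the Effros Borel structure on the space of von Neumann algebras on a separable Hilbert space \cite{Ef}. Commutants and intersections are Borel operations, and so is passing from a sequence of operators to the algebra it generates. There are Borel functions $a_n(M)$ forming a weakly dense sequence in the unit ball of $M$. The injective factors, and the factors of each type, form Borel sets \cite{HW}.

\begin{lemma}\label{coding}
There is a Borel map $M\mapsto\nu_M\in\Erg(\Q)$ on type $\III$ factors such that $(W,\nu_M)$ is conjugate to the restriction to $\Q$ of the flow of weights of $M$.
\end{lemma}

\begin{proof}
Restrict to $M$ a fixed faithful normal state on the algebra of all bounded operators, and let $\Omega$ be the GNS vector. The Gram-Schmidt process applied to the vectors $a_n(M)\Omega$ identifies the GNS space with $\ell^2$, in such a way that the $a_n(M)$ have Borel matrix coefficients. The graph of the Tomita operator is the closed real span of the pairs $(a\Omega,a^*\Omega)$, with $a=a_n(M)$ or $ia_n(M)$. So the projection onto this graph is Borel in $M$, and hence so are the modular unitaries. The standard generators of the crossed product by the modular group, acting on $L^2(\R,\ell^2)$, are therefore Borel in $M$. So is the centre $Z_M$ of the crossed product.

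The flow of weights is the dual action $\theta$ on $Z_M$, and it is implemented by unitaries that do not depend on $M$. Choose a Borel sequence of self-adjoint contractions $z_n(M)$ generating $Z_M$. Let $\nu_M$ be the joint distribution of $(\theta_q(z_n(M)))_{n\in\N,q\in\Q}$ in a fixed faithful normal state. Its moments are Borel in $M$. It is ergodic, since $\theta$ is continuous and ergodic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Injective type $\III$ factors are isomorphic exactly when their flows of weights are conjugate \cite{Co,Kr,Ha}. By continuity, two flows are conjugate exactly when their restrictions to $\Q$ are. So by Lemma \ref{coding} and Theorem \ref{reduction}, the map $M\mapsto M_{a(\nu_M)}$ reduces isomorphism of injective type $\III$ factors to isomorphism of $\ITPFI_2$ factors of type $\III_0$. The semifinite injective factors form countably many isomorphism classes \cite{Co}, each of them Borel. We send these classes to Powers factors of distinct types $\III_\lambda$, $0<\lambda<1$. This gives one reduction.

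The other holds because $\ITPFI_2$ factors are injective and depend on their eigenvalue lists in a Borel way \cite[\S 3]{ST10}.

Isomorphism of factors is analytic \cite{ST09}. Conjugacy of ergodic measure preserving transformations is a complete analytic set \cite{FRW}. It reduces to isomorphism of $\ITPFI_2$ factors by Theorem \ref{reduction} with $\Lambda=\Z$, so the latter is complete analytic as well.
\end{proof}

\begin{remarks}
1. Theorem \ref{odometer} follows. An ergodic nonsingular transformation of a non-atomic space has an injective group-measure space factor. This factor depends on the transformation in a Borel way, since its standard generators do. By \cite{Kr}, two such transformations are orbit equivalent exactly when their factors are isomorphic. An $\ITPFI_2$ factor of type $\III$ is the factor of the odometer on $\{0,1\}^\N$ with the non-atomic product measure given by its eigenvalue list. All factors in the range of our reduction are of type $\III$. So the reduction of Theorem \ref{main} gives the one required, and complete analyticity follows as above.

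\medskip

2. By Theorem \ref{reduction}, every lower bound for conjugacy of ergodic transformations is also a lower bound for isomorphism of the factors $M_a$. The turbulence theorem of Foreman and Weiss \cite{FW} thus gives back the theorem of \cite{ST10}. Peng's theorem \cite{Pe} shows that isomorphism of $\ITPFI_2$ factors is not Borel reducible to any orbit equivalence relation of a Polish group with a two-sided invariant metric. Foreman has announced that isomorphism of countable graphs reduces to conjugacy of ergodic transformations (see \cite{Fo}). Granting this, $\ITPFI_2$ factors lie strictly above all classes of countable structures.

\medskip

3. We have not decided whether isomorphism of \emph{all} separable factors reduces to isomorphism of $\ITPFI_2$ factors, or whether the latter is universal for orbit equivalence relations of the unitary group (compare the conjecture discussed in \cite{TL}). By Theorem \ref{main}, each of these questions is equivalent to the same question for injective factors.
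\end{remarks}

\end{document}
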